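\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\HS{\mathrm{HS}}
\def\eps{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Cost}{Cost}
\DeclareMathOperator{\dist}{dist}
\newcommand{\sumQ}{\sideset{}{^L}\sum_Q}
\newcommand{\sums}{\sideset{}{^*}\sum}

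\begin{document}
\title[Pointwise convergence for two commuting transformations]{Pointwise convergence of bilinear ergodic series and averages for two commuting transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ and $T$ be commuting measure preserving transformations of a probability space. We show that the series $\sum_{0<|n|\le N}f(S^nx)g(T^nx)/n$ and the averages $\frac1N\sum_{n=1}^Nf(S^nx)g(T^nx)$ converge almost everywhere, and we determine all pairs $(p,q)$ for which this holds whenever $f\in L^p$ and $g\in L^q$. We also prove $r$-variation estimates for every $r>2$, and the jump inequality at $r=2$.
\end{abstract}
\maketitle

\section{Introduction}

By a system we mean a probability space $(X,\Sigma,\mu)$ together with two commuting, invertible, bimeasurable, measure preserving maps $S,T:X\to X$. We study
$$\cA_N(f,g)(x)=\frac1N\sum_{n=1}^Nf(S^nx)g(T^nx),\qquad \cH_N(f,g)(x)=\sum_{0<|n|\le N}\frac{f(S^nx)g(T^nx)}{n}.$$
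The following theorem is due to Bourgain for the averages and to Demeter for the series.

\begin{theorem}[\cite{Bo2}, \cite{De}]\label{t.old}
If $T=S^{-1}$ and $f,g\in L^\infty(X)$, then $\cA_N(f,g)$ and $\cH_N(f,g)$ converge almost everywhere.
\end{theorem}

Lacey's maximal inequalities \cite{La} extend this to $f\in L^p$, $g\in L^q$ with $p,q>1$ and $\frac1p+\frac1q<\frac32$. Do, Oberlin and Palsson \cite{DOP} bounded the $r$-variation of these averages for large $r$, and Becker and Durcik \cite{BD} reached every $r>2$ when $\frac1p+\frac1q\le1$. On the real line, Zeng and Fan \cite{ZF} obtained every $r>2$ for $\frac1p+\frac1q<\frac32$, both for averages and for singular integrals.

Much less has been known for general commuting $S$ and $T$. The averages converge in norm \cite{CL}, with sharp norm-variation bounds \cite{DKST}. Their pointwise convergence is a long-standing problem, see \cite{DT} and \cite[Section 1.2]{BD}. The Euclidean counterpart of $\cH_N$ is the triangular Hilbert transform. It was recently bounded from $L^3\times L^3$ to $L^{3/2}$ by OpenAI \cite{O1,O2}, together with its $r$-variation for $r>2$.

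We remove the hypothesis $T=S^{-1}$ from both halves of Theorem \ref{t.old}, and find the exact range of exponents.

\begin{theorem}\label{t.main}
Let $1\le p,q\le\infty$.
\begin{enumerate}
\item[(i)] The averages $\cA_N(f,g)$ converge almost everywhere for every system and all $f\in L^p$, $g\in L^q$ if and only if $\frac1p+\frac1q\le1$.
\item[(ii)] The series $\cH_N(f,g)$ converge almost everywhere for every system and all $f\in L^p$, $g\in L^q$ if and only if $\frac1p+\frac1q\le1$ and $p,q>1$.
\end{enumerate}
\end{theorem}

The convergence is quantitative. For a sequence $(a_N)$, consider the increments $|a_{N_i'}-a_{N_i}|$ along indices $N_1\le N_1'\le N_2\le\dots\le N_J'$. Let $\cW_J$ be the supremum of their sums, with $J$ fixed. With $J$ free, let $\cV^r$ be the supremum of their $\ell^r$ norms, and let $\cN_\lambda$ be the supremum of the number of increments exceeding $\lambda$. For sequences of functions these quantities are taken pointwise. We write $\|\cdot\|_{[s]}$ for the $L^s$ norm if $s>1$, and for the $L^{1,\infty}$ quasinorm if $s=1$.

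\begin{theorem}\label{t.quant}
Let $1<p,q<\infty$, $\frac1s=\frac1p+\frac1q\le1$ and $r>2$. Let $a_N$ be $\cA_N(f,g)$ or $\cH_N(f,g)$. Then for all $J\ge1$ and $\lambda>0$
$$J^{-1/2}\|\cW_J(a_N)\|_{[s]}+\|\cV^r(a_N)\|_{[s]}+\|\lambda\,\cN_\lambda(a_N)^{1/2}\|_{[s]}\lesssim_{p,q,r}\|f\|_p\|g\|_q .$$
Here $\mu$ is allowed to be $\sigma$-finite.
\end{theorem}

\begin{remark}
The condition $r>2$ is needed already for linear averages, see the discussion in \cite{BD}. The jump inequality with exponent $\frac12$ appears to be new even for $T=S^{-1}$. We do not improve the range $\frac1p+\frac1q<\frac32$ known in that special case, and we prove nothing about three or more transformations.
\end{remark}

Both theorems are derived from an inequality on $\Z^2$. For $K:\Z\to\R$ put
$$\Pi_K(F,G)(z,x)=\sum_{y}F(x,y)G(y,z)K(x+y+z).$$
Throughout, $K_N(n)$ stands for either $\frac1N1_{1\le n\le N}$ or $\frac1n1_{0<|n|\le N}$.

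\begin{theorem}\label{t.Z}
For $p,q,s,r$ as above, $J\ge1$, and finitely supported $F,G:\Z^2\to\R$,
$$J^{-1/2}\|\cW_J(\Pi_{K_N}(F,G))\|_{[s]}+\|\cV^r(\Pi_{K_N}(F,G))\|_{[s]}\lesssim_{p,q,r}\|F\|_p\|G\|_q .$$
\end{theorem}

We also obtain bounds for the triangular Hilbert transform in the whole open Banach range, and weak type bounds on its edge $s=1$.

\begin{corollary}\label{c.tht}
For $p,q,s,r$ as above, $F\in L^p(\R^2)$ and $G\in L^q(\R^2)$,
$$\Big\|\sup_{J,\ 0<t_0<\dots<t_J}\Big(\sum_{j=1}^J\Big|\int_{t_{j-1}<|t|<t_j}F(x+t,y)G(x,y+t)\frac{dt}t\Big|^r\Big)^{1/r}\Big\|_{[s]}\lesssim\|F\|_p\|G\|_q .$$
\end{corollary}

The case $p=q=3$ of the corollary is the main theorem of \cite{O2}, where $\cW_J$ is bounded with the constant $J^{1/2}\log(2+J)$. Our argument is self-contained, but its starting point comes from \cite{O1,O2}. There the form is written through traces of products of three matrices, as in \cite{KTZ}, and these traces are estimated by ordering singular values. The resulting terms are paid for by a convex spectral energy of two adjacent matrices, whose mixed derivatives are controlled by energies of single matrices. This develops the telescoping method of \cite{Ko,Du}. The use of $\cW_J$ is also taken from \cite{O2}.

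The energy in \cite{O2} is $\tr A^{3/2}$, which is tied to the exponent $3$. Three further ingredients allow us to treat averages and all exponents. The first is a discrete telescoping lemma which is uniform in the range of translations of the kernel. The second is a maximal Bessel inequality at each level of singular values. It uses the energy $\tr A-\log\det(1+A)$ and a chaining argument in the spirit of Bourgain's multi-frequency lemma \cite{Bo1}. The third is an estimate for functions of small density, proved with a resolvent energy and an extrapolation. The last two play the parts that the Bessel and single tree estimates play in \cite{LT,De}.

Section \ref{s.erg} deduces the results above from Theorem \ref{t.Z} and gives the counterexamples. Section \ref{s.dis} reduces a restricted type version of Theorem \ref{t.Z} to a model sum. Sections \ref{s.bes} and \ref{s.den} contain the two main estimates, and Section \ref{s.mod} bounds the model sum. Theorem \ref{t.Z} is proved in Section \ref{s.end}.

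\section{Notation}

Intervals are subsets of $\Z$, in arbitrary position unless they are called dyadic. We write $u_\ell=\ell^{-1}1_{[0,\ell)}$ and $\nabla K(n)=K(n+1)-K(n)$. The uncentered Hardy--Littlewood maximal operator on $\Z$ is $\cM$. Implicit constants may depend on the exponents and on $\eps$, which is an arbitrarily small positive number.

Each of the variables $x,y,z$ will range over its own space $\Z\times\Omega$, where $\Omega$ is a finite set with a positive measure. We write $dx$ and $|\cdot|$ for the product with counting measure, and the sum in $\Pi_K$ becomes $\int dy$. Distances, and expressions like $x+y+z$, refer to the integer components. A variable is \emph{plain} if its $\Omega$ is a single point of mass one. Other variables are needed only for the case $s=1$.

The real spaces $L^1(I)$ and $L^2(I)$ refer to the measure $|I|^{-1}dx$ on $I\times\Omega$, and so do the kernels of operators on them. We write $\|A\|$ for the operator norm, $\|A\|_{\HS}$ for the Hilbert--Schmidt norm, and $\|A\|_{L^1}$ for the $L^1$ norm of the kernel. We also set
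$$\|A\|_{(\eta)}=\sup\{|\tr(YA)|:\ \|Y\|\le1,\ \text{the kernel of $Y$ is bounded by }\eta\}\le\eta\|A\|_{L^1}.$$
The letter $h$ denotes multiplication by $1$ on the left half of the relevant interval and by $-1$ on its right half.

The order of symmetric operators is $\preceq$. On operators $A\succeq0$ the function $P(A)=A(1+A)^{-1}$ is monotone and concave. The quantity $\tr(hAhB)$ is nonnegative and increasing in $A,B\succeq0$. If $0\preceq A\preceq B$, then a bound for the kernel of $B$ is also a bound for that of $A$, since the largest entry of a positive kernel lies on the diagonal.

\section{Pointwise convergence for averages and series}\label{s.erg}

\subsection{Proof of Theorem \ref{t.quant} and Corollary \ref{c.tht}}
We may take $f,g$ real. We use Calder\'on's transference. Restrict to $N\le N_0$. For $\xi\in X$ let $f_\xi(i,j)=f(S^iT^j\xi)1_{|i|,|j|\le R+N_0}$, and define $g_\xi$ likewise. With $F(x,y)=f_\xi(x+y,-x)$ and $G(y,z)=g_\xi(-z,y+z)$ we have
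$$\Pi_{K_N}(F,G)(-i,-j)=a_N(S^iT^j\xi),\qquad |i|,|j|\le R.$$
Apply Theorem \ref{t.Z}, raised to the power $s$ if $s>1$ and at a fixed level if $s=1$. Integrate in $\xi$, use H\"older's inequality, and divide by $(2R+1)^2$. Letting $R\to\infty$ and then $N_0\to\infty$ gives the bounds for $\cW_J$ and $\cV^r$.

For the jumps, note that $\cN_\lambda\ge J$ implies $\cW_J\ge\lambda J$. Thus $\lambda\cN_\lambda^{1/2}>t$ implies $J^{-1/2}\cW_J\ge t$ for $J=\lceil t^2/\lambda^2\rceil$. This settles the case $s=1$.

For $s>1$ we interpolate, compare \cite{MSZ}. Let $\|f\|_p=\|g\|_q=1$, $t_i=2^{i/2}\lambda$ and $U_i(f,g)=2^{-i/2}\cW_{2^i}(a_N)$. Then
$$\|\lambda\cN_\lambda^{1/2}\|_s^s\lesssim\sum_{i\ge0}t_i^s\,\mu\{U_i(f,g)\ge t_i\}.$$
Split $f$ at height $t_i^{s/p}$, and use the exponent $\tilde p=p-\eps$ for its large part and $\tilde p=p+\eps$ for its small part. Split $g$ in the same way at height $t_i^{s/q}$. For each of the four resulting pairs $(f_i,g_i)$, the bound for $\cW_J$ at $(\tilde p,\tilde q)$ and Young's inequality give
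$$t_i^s\,\mu\{U_i(f_i,g_i)\ge t_i/4\}\lesssim t_i^{s(1-\tilde p/p)}\|f_i\|_{\tilde p}^{\tilde p}+t_i^{s(1-\tilde q/q)}\|g_i\|_{\tilde q}^{\tilde q}.$$
Summing the geometric series in $i$ under the integral signs, we get $O(\|f\|_p^p+\|g\|_q^q)$.

For Corollary \ref{c.tht}, let $S,T$ be the translations of $\R^2$ by $(\delta,0)$ and $(0,\delta)$. If $F,G\in C_c(\R^2)$ and the $t_j$ are confined to a finite set, then the integrals are limits, as $\delta\to0$, of increments of $\cH_N(F,G)$. Fatou's lemma, density and monotone convergence finish the proof. \qed

\subsection{Proof of Theorem \ref{t.main}}
If $p,q>1$ and $\frac1p+\frac1q\le1$, we may lower the exponents so that both are finite. Then $\cV^3(a_N)<\infty$ almost everywhere, so $a_N$ converges. For averages with $\{p,q\}=\{1,\infty\}$, approximate the integrable function by bounded ones and use the maximal ergodic theorem.

Suppose $\frac1s=\frac1p+\frac1q>1$. Let $S=T$ be a Bernoulli shift, and let $0\le w\in L^s\setminus L^1$ depend on one coordinate. Take $f=w^{s/p}$ and $g=w^{s/q}$. By the second Borel--Cantelli lemma, each of the inequalities $w(S^nx)>n$ and $|w(S^nx)-w(S^{-n}x)|>n$ holds infinitely often for almost every $x$. Hence both $\cA_N$ and $\cH_N$ diverge.

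By symmetry, it remains to exclude $(p,q)=(1,\infty)$ for the series. Kolmogorov constructed a real integrable function on $\mathbb T=\R/\Z$ whose Fourier partial sums are unbounded almost everywhere \cite[Chapter VIII]{Zy}. So for each $k$ there are a real trigonometric polynomial $f$ with $\|f\|_1\le1$, and a bounded measurable function $\lambda$, such that
$$\Big|\int_{-1/2}^{1/2}f(x+t)\frac{\sin2\pi\lambda(x)t}t\,dt\Big|>k+1$$
on a set of measure greater than $\frac12$. Let $\delta=\frac1{2N}$. On $\mathbb T\times\mathbb T^{\Z}$ define the commuting maps
$$S(x,(t_j))=(x+\delta,(t_{j+1})),\qquad T(x,(t_j))=(x,(t_j+\delta\lambda(x+j\delta))),$$
and let $g=e^{2\pi it_0}$. The imaginary part of $\bar g\,\cH_N(f,g)$ is a Riemann sum for the integral above. So for large $N$ we have $|\cH_N(f,g)|>k$ on a set of measure greater than $\frac12$.

Take the product of these systems over $k$. Suppose that on it $\cH^*=\sup_N|\cH_N|$ is finite almost everywhere for all $(f,g)\in L^1\times L^\infty$. By Baire's theorem, one of the closed sets $\{(f,g):\mu\{\cH^*(f,g)>n\}\le\frac18\}$ has an interior point. By bilinearity there is then a $C$ such that $\mu\{\cH^*(f,g)>C\}\le\frac12$ whenever $\|f\|_1,\|g\|_\infty\le1$. This fails for the examples with $k>C$. \qed

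\section{Discretization}\label{s.dis}

For $k\ge1$ put $\psi_k=(u_{2^{k-1}}-u_{2^k})^{*3}$. This is the triple convolution of a Haar function.

\begin{lemma}\label{l.rep}
There are functions $\varphi_k$, $k\ge0$, and $c_k$, $k\ge1$, on $\Z$ such that
$$\varphi_0=\delta_0,\qquad\varphi_{k-1}-\varphi_k=c_k*\psi_k .$$
Here $\varphi_k$ is supported in $[0,8\cdot2^k]$, has sum $1$, and $|\varphi_k|\lesssim2^{-k}$. The function $c_k$ is supported in $[0,5\cdot2^k]$, has sum $0$, and $|\nabla c_k|\lesssim4^{-k}$.
\end{lemma}

\begin{proof}
Let $\ell=2^k$ and $\varphi_k=u_\ell^{*5}*\theta_k$. We choose $\theta_k$, supported on $\{0,\ell,2\ell,3\ell\}$, so that the moments of $\varphi_k$ of orders $0,1,2,3$ are $1,0,0,0$. In the variable $n/\ell$ this is a unitriangular system with bounded coefficients for the moments of $\theta_k$, followed by a fixed Vandermonde system. Thus $\|\theta_k\|_1\lesssim1$ and $\varphi_0=\delta_0$.

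For $k\ge1$ and $b=\ell/2$ we have $u_\ell=u_b*\frac12(\delta_0+\delta_b)$. So $\varphi_{k-1}-\varphi_k$ is the convolution of $u_b^{*5}$ with a bounded function on $\{0,b,\dots,11b\}$ which has four vanishing moments. By polynomial division this function equals $(\frac12(\delta_0-\delta_b))^{*4}*\theta_k'$, with $\theta'_k$ bounded and supported on $\{0,b,\dots,7b\}$. Since $\psi_k=(u_b*\frac12(\delta_0-\delta_b))^{*3}$, we can take $c_k=u_b^{*2}*\frac12(\delta_0-\delta_b)*\theta_k'$.
\end{proof}

We will need functions that depend on the scale.

\begin{definition}
Let $F=(F_k)_{k\ge0}$ be real functions of $(x,y)$ with $F_0=0$, $|F_k|\le1$, and a common finite support. Let $E_k$ be the union of the supports of $F_0,\dots,F_k$. We say that $F$ has \emph{density $\alpha$ in $x$} if $\|1_{E_k}(\cdot,y)\|_{L^1(I)}\le\alpha$ for all $k$, all $y$ and all intervals $I$ of length $2^k$. Density in $y$ is defined in the same way. We call $F$ a \emph{family} if it has density $1$ in both variables, which is automatic for plain variables. Its support is $\bigcup_kE_k$, and
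$$\var F=\Big\|\sum_{k\ge1}|F_k-F_{k-1}|\Big\|_\infty,\qquad\Var F=\sum_{k\ge1}\|F_k-F_{k-1}\|_1 .$$
\end{definition}

Let $F(x,y)$, $G(y,z)$, $H(z,x)$ be families. For a cube $Q=I_1\times I_2\times I_3$ of side $\ell(Q)=2^k\ge2$, let $a(Q)$ be the sum of the left endpoints of $I_1,I_2,I_3$. Let $F_Q:L^2(I_2)\to L^2(I_1)$ be the operator with kernel $F_k$, and define $G_Q$ and $H_Q$ cyclically. By Schur's test these are contractions. For an integer $L\ge1$ write
$$\sumQ=\sum_{k\ge1}\frac1{L2^k}\sum_{\ell(Q)=2^k,\ |a(Q)|\le L2^k},\qquad \Lambda_L(F,G,H)=\sumQ|\tr(hF_QhG_QhH_Q)| .$$
The next two results are proved in Sections \ref{s.den} and \ref{s.mod}, respectively.

\begin{proposition}[Density estimate]\label{p.den}
If $G$ has density $\alpha$ in $y$ and density $\beta$ in $z$, where $0<\alpha,\beta\le1$, then uniformly in $L$
$$\sumQ\|F_QhG_Q\|_{\HS}^2\lesssim(\alpha\beta)^{-\eps}(\alpha\beta\Var F+\alpha\Var G).$$
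\end{proposition}

\begin{theorem}\label{t.model}
Let $F,G,H$ be families with supports of measure at most $M$, and with $\var$ at most $J_F,J_G,J_H\ge1$, respectively. Let $0<m\le M$. Assume that one of the three has support of measure at most $m$, and that the variable on which it does not depend is plain. Then
$$\Lambda_L(F,G,H)\lesssim(J_FJ_GJ_H)^{1/2}\log(2L)\,m\,(M/m)^\eps .$$
\end{theorem}

For families we put $\Pi_K[F,G]=\sum_{k\ge1}\Pi_{K*c_k*\psi_k}(F_k,G_k)$. For finitely supported $K$ the series converges absolutely. By Lemma \ref{l.rep}, it equals $\Pi_K(F_1,G_1)$ if $F_k$ and $G_k$ do not depend on $k\ge1$.

\begin{theorem}\label{t.res}
Let $x,z$ be plain, and let $F,G$ be families with $\var F,\var G\le1$. Suppose that their supports and the set $E\subset\Z^2$ have measure at most $M$. Let $0<m\le M$. Assume either that one of the two supports has measure at most $m$, or that $y$ is plain and $|E|\le m$. Then
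$$\sum_E\cW_J(\Pi_{K_N}[F,G])\lesssim J^{1/2}m(M/m)^\eps .$$
\end{theorem}

\begin{proof}[Proof, assuming Proposition \ref{p.den} and Theorem \ref{t.model}]
Let $\Delta_{k,a}=\Pi_{\delta_a*\psi_k}(F_k,G_k)$. Expanding the trace, we find
\begin{equation}\label{e.tr}
\langle\Delta_{k,a},H_k\rangle=\sum_{\ell(Q)=2^k,\ a(Q)=a}\tr(hF_QhG_QhH_Q).
\end{equation}
So if $|\gamma_k|\le(L2^k)^{-1}1_{[-L2^k,L2^k]}$ for all $k$, then
\begin{equation}\label{e.dom}
\sum_k|\langle\Pi_{\gamma_k*\psi_k}(F_k,G_k),H_k\rangle|\le\Lambda_L(F,G,H).
\end{equation}
The cubes in \eqref{e.tr} satisfy $\sum\|H_Q\|_{\HS}^2=\|H_k\|_2^2$. By duality and Proposition \ref{p.den} with $\alpha=\beta=1$,
\begin{equation}\label{e.L2}
\sum_k\frac1{L2^k}\sum_{|a|\le L2^k}\|\Delta_{k,a}\|_2^2\lesssim M .
\end{equation}

For the averages let $\Theta_j=u_{2^j}*u_{2^j}$. For the series let $\Theta_j(n)=\frac1n\min\{1,(2-2^{-j}|n|)_+\}$, with $\Theta_j(0)=0$. Put $R_{j,N}=K_N-\Theta_j$ for $2^j\le N\le2^{j+1}$. We estimate separately the two terms of $K_N=\Theta_{j(N)}+R_{j(N),N}$, where $j(N)=\lfloor\log_2N\rfloor$. By monotone convergence we may keep $j$ bounded. Below, $k=j-d\ge1$ with $d\in\Z$, and $L_d=7\cdot2^{\max(d,0)}$. If $K$ is supported in $[-2^{j+1},2^{j+1}]$, then $K*c_k$ is supported in $[-L_d2^k,L_d2^k]$.

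\emph{The smooth term.} Choosing the extremal indices and signs at each point of $E$, we write
$$\sum_E\cW_J(\Pi_{\Theta_j}[F,G])=\sum_{j\ge1}\langle\Pi_{\Theta_j-\Theta_{j-1}}[F,G],H_j\rangle .$$
Here $H$ is a family supported in $E$ with $\var H\le2J$, and we set $H_j=0$ for $j\le0$. The kernel $K=\Theta_j-\Theta_{j-1}$ has sum zero and $|\nabla K|\lesssim4^{-j}$. The cancellation of $c_k$ for $d\ge0$, and that of $K$ for $d<0$, give $|K*c_k|\lesssim2^{-|d|}(L_d2^k)^{-1}$. For each $d$, apply \eqref{e.dom} and Theorem \ref{t.model} to $(H_{k+d})_{k\ge1}$. The sum over $d$ is $O(J^{1/2}m(M/m)^\eps)$.

\emph{The remainder.} Since $\cW_J\le J^{1/2}\cV^2$, it is enough to bound $\cV^2$. We use the Rademacher--Menshov decomposition. For $0\le\nu\le j$, let $\cK_{j,\nu}$ consist of the kernels $R_{j,N+2^{j-\nu}}-R_{j,N}$ with $N\in[2^j,2^{j+1})\cap2^{j-\nu}\Z$, together with $R_{j,2^j}$ if $\nu=0$. Each $R_{j,N}$, and each $R_{j,N'}-R_{j,N}$ with $N<N'$, is a sum involving at most two members of each $\cK_{j,\nu}$. If we expand a sequence of nonoverlapping increments in this way, every kernel is used at most three times. By Minkowski's inequality,
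$$\cV^2(\Pi_{R_{j(N),N}}[F,G])\lesssim\sum_{\nu\ge0}\sum_{d\in\Z}S_{\nu,d},\qquad S_{\nu,d}^2=\sum_j\sum_{K\in\cK_{j,\nu}}|\Pi_{K*c_k*\psi_k}(F_k,G_k)|^2 .$$
By inspection, each $K\in\cK_{j,\nu}$ has sum zero, $\|K\|_1\lesssim2^{-\nu}$ and $\|\nabla K\|_1\lesssim2^{-j}$. Also $\sum_{K\in\cK_{j,\nu}}|K|\lesssim2^{-j}$ pointwise. Consequently
\begin{equation}\label{e.K}
\sum_{K\in\cK_{j,\nu}}|K*c_k|\lesssim(L_d2^k)^{-1},\qquad\|K*c_k\|_1\lesssim2^{-\max(\nu,|d|)}.
\end{equation}
Linearize $S_{\nu,d}$ by Khintchine's inequality. For each choice of signs, the first bound in \eqref{e.K} lets us apply \eqref{e.dom} and Theorem \ref{t.model}, with $|H_k|=1_E$ and $H_k$ independent of $k\ge1$. Hence $\sum_ES_{\nu,d}\lesssim(1+|d|)m(M/m)^\eps$. On the other hand, the Cauchy--Schwarz inequality gives
$$|\Pi_{K*c_k*\psi_k}(F_k,G_k)|^2\le\|K*c_k\|_1\sum_a|K*c_k(a)|\,|\Delta_{k,a}|^2 .$$
So $\sum_ES_{\nu,d}\le|E|^{1/2}\|S_{\nu,d}\|_2\lesssim2^{-\max(\nu,|d|)/2}M$, by \eqref{e.K} and \eqref{e.L2}. A geometric mean of the two bounds is at most a constant times $(1+|d|)2^{-\eps\max(\nu,|d|)/2}m(M/m)^{2\eps}$. This is summable in $\nu$ and $d$.
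\end{proof}

\section{Telescoping and the maximal Bessel inequality}\label{s.bes}

\subsection{Gram systems}
Fix $L$ and put $\bar L=4L$. At scale $k$ we write $\ell=2^k$ and $b=\ell/2$. We use the probability weights
$$w_{k,n}=\delta_n*u_\ell*u_{\bar L\ell}\quad(k\ge0),\qquad w'_{k,n}=\delta_n*u_b*u_{\bar L\ell}\quad(k\ge1).$$
They satisfy
\begin{equation}\label{e.two}
w_{k,n}=\tfrac12(w'_{k,n}+w'_{k,n+b}),\qquad w'_{k,n}=\tfrac12(w_{k-1,n}+w_{k-1,n+\bar Lb}).
\end{equation}

Let $\xi$ be one of the variables $x,z$. Consider finitely many sequences $v=(v_k)_{k\ge0}$ of real functions of $(y,\xi)$, with $v_0=0$ and a common finite support. The \emph{Gram system} $A$ that they generate consists of the operators $A_k(I,w)\succeq0$ on $L^2(I)$ with kernels
$$\sum_v\int v_k(y,\xi)v_k(y',\xi)w(\xi)\,d\xi .$$
For $k\ge1$, $|I|=2^{k-1}$ and $n\in\Z$, we call
$$\big(A_k(I,w'_{k,n}),A_k(I,w'_{k,n+b})\big)\quad\text{and}\quad\big(A_k(I,w_{k-1,n}),A_k(I,w_{k-1,n+\bar Lb})\big)$$
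\emph{split pairs}, and $\big(A_k(I,w_{k-1,n}),A_{k-1}(I,w_{k-1,n})\big)$ a \emph{switch pair}. A generic pair is written $(A^0,A^1)$, and $\bar A=\frac12(A^0+A^1)$. Set
$$\Cost_\eta(A)=\sum_{\rm switch}\|A^0-A^1\|_{(\eta)}.$$
Only operators $A_k(I,w)$ with $|I|\in\{2^{k-1},2^k\}$, and with $w$ as in \eqref{e.two}, will occur. Bounds on a Gram system refer to these.

For two Gram systems $A,B$, the symbol $\sum^*$ denotes summation of a function of $A_k(I,w_{k,n_1})$ and $B_k(I,w_{k,n_2})$ over
$$k\ge1,\qquad I=[n_0,n_0+\ell),\qquad n_0+n_1+n_2\in\{-(\bar L+1)\ell,\,-(\bar L+2)\ell\}.$$

\begin{lemma}\label{l.comp}
Let $A$ and $B$ be generated by the families $F$ and $G$. Let each of $f_1,f_2$ be the identity or $P(\lambda\,\cdot)$ for some $\lambda>0$. Then
$$\sumQ\tr\big(hf_1(F_Q^*F_Q)hf_2(G_QG_Q^*)\big)\le16\sums\tr\big(hf_1(A)hf_2(B)\big).$$
\end{lemma}

\begin{proof}
The weight $w_{k,n}$ is the average of $\delta_{n+i}*u_\ell$ over $0\le i<\bar L\ell$. By concavity, each term on the right dominates the corresponding average over $(\bar L\ell)^2$ cubes. From the terms with $n_0+n_1+n_2=-(\bar L+1)\ell$, a cube with $|a(Q)|\le L\ell$ receives the total weight $(\bar L\ell-|a(Q)+\ell+1|)/(\bar L\ell)^2\ge1/(16L\ell)$.
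\end{proof}

\begin{lemma}[Telescoping]\label{l.tel}
Let $\Psi\ge0$ be a function of an operator of $A$ and an operator of $B$ on the same space, with $\Psi(0,0)=0$. For a term of $\sum^*$, let $\Gamma$ be the average of $\Psi$ over the two halves of $I$ minus its value at $I$, with $k$ and the weights unchanged. Assume $\Gamma\ge0$.

Write $\Psi_{ij}=\Psi(A^i,B^j)$ and $\square=\Psi_{00}+\Psi_{11}-\Psi_{01}-\Psi_{10}$. Suppose that $d,d'\ge0$ are functions on the pairs of $A$ and of $B$, respectively, such that for pairs on the same interval
\begin{align}
\Psi(\bar A,\bar B)+|\square|&\le\tfrac12(\Psi_{01}+\Psi_{10})+d+d'&&\text{(split pairs)},\label{e.split}\\
\Psi_{00}&\le\Psi_{11}+d+d'&&\text{(switch pairs)}.\label{e.switch}
\end{align}
Then $\sum^*\Gamma\le2\sum d+2\sum d'$, where the last two sums run over all split and switch pairs.
\end{lemma}

\begin{proof}
Fix $k\ge1$. Let $e_1(t)$, $e_2(t)$, $e_3(t)$ be the sums of $\Psi(A_k,B_k)$ over $n_0+n_1+n_2=-\bar L\ell+tb$, with the following choices. For $e_1$ use $I=[n_0,n_0+\ell)$ and the weights $w_{k,n_1},w_{k,n_2}$. For $e_2$ use $I=[n_0,n_0+b)$ and the same weights. For $e_3$ use $I=[n_0,n_0+b)$ and $w'_{k,n_1},w'_{k,n_2}$. These sums are finite. In each of them $(n_0,n_1)$ runs once through $\Z^2$, and so does $(n_0,n_2)$.

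Put $\mathcal E_k=e_1(-2)+e_1(-4)$ and $\mathcal E_0=0$. Let $\Gamma_k$ be the part of $\sum^*\Gamma$ at scale $k$. Then
$$\mathcal E_k+\Gamma_k=\tfrac12\big(e_2(-4)+e_2(-3)+e_2(-2)+e_2(-1)\big).$$
Sum \eqref{e.split} over split pairs of the first kind. Up to the sums of $d$ and $d'$, this gives both
$$e_2(t)\le e_3(t+1)\qquad\text{and}\qquad e_2(t)\le3e_3(t+1)-e_3(t)-e_3(t+2).$$
Use the first inequality for $t=-4,-1$ and the second for $t=-3,-2$. The terms $e_3(-3)$ and $e_3(0)$ cancel, and we are left with $e_3(-1)+e_3(-2)$.

Next apply \eqref{e.split} to split pairs of the second kind, discarding $|\square|$. This replaces the weights by $w_{k-1,\cdot}$ and adds $\bar Lb$ to $n_0+n_1+n_2$, which becomes $-(\bar L+1)b$ or $-(\bar L+2)b$. Finally \eqref{e.switch} replaces $A_k,B_k$ by $A_{k-1},B_{k-1}$. Thus $\mathcal E_k+\Gamma_k$ is at most $\mathcal E_{k-1}$ plus twice the sums of $d$ and $d'$ over the pairs at scale $k$. Sum in $k$ and use $\mathcal E_k\ge0$.
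\end{proof}

\subsection{The determinant energy}
For $A\succeq0$ let $\Phi(A)=\tr A-\log\det(1+A)$. This function is nonnegative and convex, and its gradient is $P(A)$. Its Jensen gap is the classical log-determinant divergence
$$D(A^0,A^1)=\tfrac12\Phi(A^0)+\tfrac12\Phi(A^1)-\Phi(\bar A).$$
With $X_A=\frac12(1+\bar A)^{-1/2}(A^1-A^0)(1+\bar A)^{-1/2}$ we have
\begin{equation}\label{e.gap}
D(A^0,A^1)=-\tfrac12\log\det(1-X_A^2)\ge\tfrac12\|X_A\|_{\HS}^2 .
\end{equation}
We need two consequences. First, if $C^i=\frac12(A^i+B^i)$, then
\begin{equation}\label{e.sub}
D(C^0,C^1)\le D(A^0,A^1)+D(B^0,B^1).
\end{equation}
Indeed, $X_C=Z^*(X_A\oplus X_B)Z$ for the isometry
$$Z=\frac1{\sqrt2}\begin{pmatrix}(1+\bar A)^{1/2}\\(1+\bar B)^{1/2}\end{pmatrix}(1+\bar C)^{-1/2},$$
so the singular values of $X_C$ are dominated by those of $X_A\oplus X_B$.

Second, let $A=A_k(I,w)$, and let $A_\pm$ be the corresponding operators on the halves of $I$. Then
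\begin{equation}\label{e.row}
\tfrac12\Phi(A_+)+\tfrac12\Phi(A_-)-\Phi(A)\ge\tfrac12\tr(hP(A)hP(A)).
\end{equation}
To see this, factor $A=RR^*$, where $R$ has the kernels $v_k$ and acts on a direct sum of copies of $L^2(w\,d\xi)$. The analogous factors of $A_\pm$ satisfy $R_\pm^*R_\pm=R^*(1\pm h)R$. Now use $\Phi(RR^*)=\Phi(R^*R)$, then \eqref{e.gap}, and then $R(1+R^*R)^{-1}R^*=P(A)$.

\begin{lemma}\label{l.one}
If the kernels of a Gram system $A$ are bounded by $\eta$, then
$$\sums\tr(hP(A)hP(A))+\sum_{\rm split}D(A^0,A^1)\lesssim\Cost_\eta(A).$$
\end{lemma}

\begin{proof}
Let $\mathcal E_k$ be the sum of $\Phi(A_k(I,w_{k,n}))$ over all $n$ and all $I$ of length $2^k$. Halve $I$, and then split the weight twice by \eqref{e.two}. This increases $\mathcal E_k$ by the left sides of \eqref{e.row} and by the gaps $D$ of the split pairs at scale $k$. The result is the sum of $\Phi(A^0)$ over the switch pairs at scale $k$, while the sum of $\Phi(A^1)$ over these pairs is $\mathcal E_{k-1}$. Since $P(A^0)\preceq A^0$, convexity gives
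\begin{equation}\label{e.conv}
\Phi(A^0)-\Phi(A^1)\le\tr\big(P(A^0)(A^0-A^1)\big)\le\|A^0-A^1\|_{(\eta)}.
\end{equation}
Sum in $k$, and note that each $A_k(I,w_{k,n})$ with $|I|=2^k$ occurs twice in $\sum^*$.
\end{proof}

\subsection{Chaining}
The direct bound for the cost of a family is $\eta\Var F$. This is too large for us, and we pass to a majorant.

\begin{lemma}\label{l.chain}
Let $A$ be generated by a family $F$, and let $\nu\ge1$ be an integer. There is a Gram system $\tilde A\succeq A$ whose kernels and operator norms are $O(\nu^2)$, and which satisfies
$$\Cost_\eta(\tilde A)\lesssim\nu(\nu+\eta2^{-\nu})\Var F\qquad\text{for all }\eta>0.$$
\end{lemma}

\begin{proof}
For $0\le l\le\nu$ we construct an approximation $F^l$ of $F$, separately for each $\xi$. Start with $F_0^l=0$. Let $k\ge1$ and let $I$ be dyadic of length $2^k$. If $\|F_k-F^l_{k-1}\|_{L^1(I)}>2^{-l}$, call $I$ an \emph{$l$-update} and put $F_k^l=F_k$ on $I$. Otherwise put $F^l_k=F^l_{k-1}$ on $I$. In both cases $\|F_k-F_k^l\|_{L^1(I)}\le2^{-l}$. Since $F$ has density $1$, we have $F^0=0$.

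At each point, $F^l$ runs through a subsequence of the values of $F$. So its variation in $k$ is at most that of $F$, and $F^l_k$ is supported in $E_k$. In particular
\begin{equation}\label{e.upd}
\int\sum_{l\text{-updates }I}|I|\,d\xi\le2^l\Var F .
\end{equation}
Let $v^l=F^l-F^{l-1}$ for $1\le l\le\nu$, and let $v^{\nu+1}=F-F^\nu$. These add up to $F$. Let $\tilde A$ be $\nu+1$ times the Gram system that they generate. Then $\tilde A\succeq A$ by the Cauchy--Schwarz inequality. The bounds on kernels and norms follow from $|v_k^l|\le2\cdot1_{E_k}$ and Schur's test.

Since $\sum_nw_{k-1,n}=1$ pointwise,
$$\Cost_\eta(\tilde A)\le(\nu+1)\sum_{l=1}^{\nu+1}\int\sum_k\sum_{|I|=2^{k-1}}\|v^l_k\otimes v^l_k-v^l_{k-1}\otimes v^l_{k-1}\|_{(\eta)}\,d\xi ,$$
where the rank one operators act on $L^2(I)$. Covering $I$ by two dyadic intervals, we see that $v^l_k$ and $v^l_{k-1}$ are $O(2^{-l})$ in $L^1(I)$.

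For $l\le\nu$, the summand is at most $\|v^l_k\|_{L^2(I)}^2+\|v^l_{k-1}\|_{L^2(I)}^2\lesssim2^{-l}$. It vanishes unless $I$ meets an $l$-update or an $(l-1)$-update $I'$ of length $2^k$. Each $I'$ meets at most $2|I'|$ intervals $I$. By \eqref{e.upd}, each such $l$ contributes $O(\Var F)$ to the sum over $l$.

For $l=\nu+1$ we use $\|\cdot\|_{(\eta)}\le\eta\|\cdot\|_{L^1}$. The summand is $O(\eta2^{-\nu}\|v^l_k-v^l_{k-1}\|_{L^1(I)})$, and the contribution is $O(\eta2^{-\nu}\Var F)$.
\end{proof}

\begin{proposition}[Maximal Bessel inequality]\label{p.bes}
For families $F,G$ and $\lambda_1,\lambda_2>0$,
$$\sumQ\tr\big(hP(\lambda_1F_Q^*F_Q)hP(\lambda_2G_QG_Q^*)\big)\lesssim\log^3(2+\lambda_1+\lambda_2)\,(\lambda_1\Var F+\lambda_2\Var G).$$
\end{proposition}

\begin{proof}
Let $\nu=\lceil\log_2(2+\lambda_1+\lambda_2)\rceil$. Let $A$ and $B$ be the majorants from Lemma \ref{l.chain} for $F$ and $G$, multiplied by $\lambda_1$ and $\lambda_2$. Their kernels are bounded by $\eta=C\nu^22^\nu$, and
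$$\Cost_\eta(A)+\Cost_\eta(B)\lesssim\nu^3(\lambda_1\Var F+\lambda_2\Var G).$$
Take $\Psi(A,B)=\Phi(\frac{A+B}2)$. Both $P(A)$ and $P(B)$ are dominated by $2P(\frac{A+B}2)$, so \eqref{e.row} gives $\Gamma\ge\frac18\tr(hP(A)hP(B))$.

By \eqref{e.sub}, each of $\frac12(\Psi_{00}+\Psi_{11})$ and $\frac12(\Psi_{01}+\Psi_{10})$ exceeds $\Psi(\bar A,\bar B)$ by an amount between $0$ and $D(A^0,A^1)+D(B^0,B^1)$. Thus \eqref{e.split} holds with $d=d'=2D$. By \eqref{e.conv}, the inequality \eqref{e.switch} holds with $d=\|A^0-A^1\|_{(\eta)}$ and $d'=\|B^0-B^1\|_{(\eta)}$. Now combine Lemmas \ref{l.comp}, \ref{l.tel} and \ref{l.one}, and the monotonicity of $P$.
\end{proof}

\section{The density estimate}\label{s.den}

We prove Proposition \ref{p.den}. Put
$$\kappa=\alpha\beta,\qquad\nu=1+\lceil\log_2(1/\kappa)\rceil,\qquad W=\Var F+\beta^{-1}\Var G.$$
Let $A$ be the majorant for $F$ from Lemma \ref{l.chain}. Then
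\begin{equation}\label{e.costA}
\Cost_\eta(A)\lesssim\nu^3W\qquad\text{for }\eta\lesssim\nu^2/\kappa.
\end{equation}
Let $B$ be the Gram system of $G$ divided by $8\kappa$. By Lemma \ref{l.comp}, it suffices to show that
\begin{equation}\label{e.goal}
\sums\tr(hAhB)\lesssim\kappa^{-\eps}W .
\end{equation}

On intervals of half the length, the densities of $G$ at most double. Hence the kernels of $B$ are bounded by $1/\kappa$, and its operators have norm at most $\frac12$ on $L^1$, $L^2$ and $L^\infty$. The computation at the end of Lemma \ref{l.chain} gives
\begin{equation}\label{e.costB}
\sum_{\rm switch}\|B^0-B^1\|_{L^1}\le\frac{3\alpha}{8\kappa}\Var G\le W .
\end{equation}
Since $\|B\|\le\frac12$, Lemma \ref{l.one} and \eqref{e.gap} yield the crude bound
\begin{equation}\label{e.crude}
\sums\tr(hBhB)+\sum_{\rm split}\|B^0-B^1\|_{\HS}^2\lesssim W/\kappa .
\end{equation}

For $0<t\le1$ we apply Lemma \ref{l.tel} to
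$$\Psi(A,B)=\tr\big(A(\cR-1)\big),\qquad\cR=(1-tB)^{-1}.$$
Note that $1\preceq\cR\preceq2$. For a pair we write $\cR^i=(1-tB^i)^{-1}$.

\emph{Halving the interval.} Factor $A=RR^*$ and $tB=YY^*$ as in the proof of \eqref{e.row}. Then $\Psi=\tr(CU^{-1}C^*)$, where $C=R^*Y$ and $U=1-Y^*Y$. On the halves of $I$ these become $C_\pm=C\pm R^*hY$ and $U_\pm=U\mp Y^*hY$, and $\frac12\preceq U_\pm\preceq1$. With $Z=CU^{-1}$, completing the square gives
$$\Gamma=\frac12\sum_\pm\tr\big((C_\pm-ZU_\pm)U_\pm^{-1}(C_\pm-ZU_\pm)^*\big).$$
Moreover $C_\pm-ZU_\pm=\pm R^*(1+YU^{-1}Y^*)hY=\pm R^*\cR hY$. Therefore
$$\Gamma\ge t\,\|A^{1/2}\cR hB^{1/2}\|_{\HS}^2 .$$

\emph{Split pairs.} Let $A'=A^1-A^0$ and $\cR'=\cR^1-\cR^0$, so that $\square=\tr(A'\cR')$. The operator $(1-t\bar B)^{-1}$ is the harmonic mean of $\cR^0$ and $\cR^1$. Hence
$$\tfrac12(\cR^0+\cR^1)-(1-t\bar B)^{-1}=\tfrac12\cR'(\cR^0+\cR^1)^{-1}\cR'\succeq\tfrac18(\cR')^2,$$
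and so
$$\tfrac12(\Psi_{01}+\Psi_{10})-\Psi(\bar A,\bar B)\ge\tfrac18\tr(\bar A(\cR')^2)-\tfrac14|\square| .$$
In an orthonormal eigenbasis of $\bar A$, with eigenvalues $a_i$, we have
$$\frac54|\square|\le\frac1{16}\sum_{i,j}(a_i+a_j+\kappa)|\cR'_{ij}|^2+7\sum_{i,j}\frac{|A'_{ij}|^2}{a_i+a_j+\kappa}.$$
The first term on the right is $\frac18\tr(\bar A(\cR')^2)+O(\kappa\|B^0-B^1\|_{\HS}^2)$. For the second, \eqref{e.gap} gives for every $\sigma>0$
$$\sigma D(A^0/\sigma,A^1/\sigma)\ge\frac18\sum_{i,j}\frac{\sigma|A'_{ij}|^2}{(\sigma+a_i)(\sigma+a_j)} .$$
Let $\sigma$ run through the $O(\nu)$ numbers $\kappa,2\kappa,4\kappa,\dots$ up to a large multiple of $\nu^2$. Each $a_i+a_j+\kappa$ is comparable to one of them. Thus \eqref{e.split} holds with
$$d\lesssim\sum_\sigma\sigma D(A^0/\sigma,A^1/\sigma),\qquad d'\lesssim\kappa\|B^0-B^1\|_{\HS}^2 .$$
By Lemma \ref{l.one} for $A/\sigma$ and \eqref{e.costA}, the sum of $d$ over split pairs is $O(\nu^4W)$. By \eqref{e.crude}, the sum of $d'$ is $O(W)$.

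\emph{Switch pairs.} The resolvent identity gives
$$\Psi_{00}-\Psi_{11}=\tr\big((\cR^0-1)(A^0-A^1)\big)+t\tr\big(\cR^1A^1\cR^0(B^0-B^1)\big).$$
Since $0\preceq\cR^0-1\preceq2B^0$, the first term is at most $\|A^0-A^1\|_{(2/\kappa)}$. The resolvents have norm at most $2$ on $L^1$ and on $L^\infty$, so the kernel of $\cR^1A^1\cR^0$ is $O(\nu^2)$. The second term is therefore $O(\nu^2\|B^0-B^1\|_{L^1})$. By \eqref{e.costA} and \eqref{e.costB}, these errors add up to $O(\nu^3W)$.

Lemma \ref{l.tel} now shows that
\begin{equation}\label{e.t}
\sums\|A^{1/2}(1-tB)^{-1}hB^{1/2}\|_{\HS}^2\lesssim t^{-1}\nu^4W,\qquad0<t\le1 .
\end{equation}

\emph{Extrapolation.} The left side of \eqref{e.goal} is the left side of \eqref{e.t} at $t=0$. Fix an integer $n>2/\eps$ and let $t=\kappa^{1/n}/n$. By partial fractions,
$$1=\sum_{j=1}^n(-1)^{j-1}\binom nj(1-jtB)^{-1}+n!\,(-tB)^n\prod_{j=1}^n(1-jtB)^{-1}.$$
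Insert this identity between $A^{1/2}$ and $hB^{1/2}$. The first $n$ terms are handled by \eqref{e.t}. The last one has squared Hilbert--Schmidt norm $O(t^{2n}\|A\|\tr(hBhB))$, and is handled by \eqref{e.crude}. We conclude that
$$\sums\tr(hAhB)\lesssim\kappa^{-1/n}\nu^4W+\kappa\nu^2W,$$
which implies \eqref{e.goal}. \qed

\section{The proof of Theorem \ref{t.model}}\label{s.mod}

Propositions \ref{p.den} and \ref{p.bes} apply to any two of the three families, in either order, after renaming the variables. We first combine them.

\begin{lemma}\label{l.sv}
Let $H$ have density $\alpha$ in $x$ and $\beta$ in $z$, where $0<\alpha,\beta\le1$, and let $\kappa=\alpha\beta$. Let $m>0$ and
$$V_1\ge\max(\Var F,m/\beta),\qquad V_2\ge\max(\Var G,m/\alpha),\qquad V_3\ge\max(\Var H,m).$$
Then $\Lambda_L(F,G,H)\lesssim\kappa^{1/2-\eps}(V_1V_2V_3/m)^{1/2}$.
\end{lemma}

\begin{proof}
Let $X_1=V_1^{-1/2}F_Q$, $X_2=V_2^{-1/2}G_Q$ and $X_3=V_3^{-1/2}H_Q$, with indices taken modulo $3$. Let $\sigma_i=2^{-i}m^{-1/2}$. Let $X_v^i$ be the part of the singular value decomposition of $X_v$ with singular values at most $\sigma_i$. Then $X^0_v=X_v$, and $X^i_v=0$ for large $i$. Set
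$$b_v(i)^2=\sumQ\|X_v^ihX_{v+1}^i\|_{\HS}^2 .$$
We have $(X_v^i)^*X_v^i\preceq2\sigma_i^2P(\sigma_i^{-2}X_v^*X_v)$, and the same holds for the adjoints. Apply Proposition \ref{p.bes} with the parameters $\sigma_i^{-2}/V_v\le4^i$. It gives
$$b_v(i)\lesssim(1+i)^2\sigma_i,\qquad v=1,2,3.$$
Since $X_v^i$ is obtained from $X_v$ by an orthogonal projection on either side, we also have $b_v(i)\le b_v(0)$. Proposition \ref{p.den} therefore gives
$$b_2(i)^2+b_3(i)^2\lesssim\kappa^{-\eps}\Big(\frac\kappa{V_3}+\frac\beta{V_2}+\frac\alpha{V_1}\Big)\lesssim\kappa^{1-\eps}\sigma_0^2 .$$

Telescope $\tr(hX_1^ihX_2^ihX_3^i)$ in $i$, changing one factor at a time. Each term has the form $\tr(hYhY'hY'')$. Here $Y=X_v^i-X_v^{i+1}$, while $Y'$ and $Y''$ are truncations of $X_{v+1}$ and $X_{v-1}$ at level $i$ or $i+1$. The pseudoinverse $Y^\dagger$ satisfies $Y=YY^\dagger Y$ and $\|Y^\dagger\|\le2/\sigma_i$. Hence
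\begin{align*}
|\tr(hYhY'hY'')|&=|\tr((Y''hY)Y^\dagger(YhY')h)|\\
&\le\frac2{\sigma_i}\|X_{v-1}^ihX_v^i\|_{\HS}\|X_v^ihX_{v+1}^i\|_{\HS}.
\end{align*}
Sum over $Q$ by the Cauchy--Schwarz inequality. Every product $b_{v-1}b_v$ contains $b_2$ or $b_3$, so
$$\frac{\Lambda_L(F,G,H)}{(V_1V_2V_3)^{1/2}}\lesssim\sigma_0\sum_{i\ge0}(1+i)^2\min\{(1+i)^22^{-i},\kappa^{(1-\eps)/2}\}\lesssim\sigma_0\kappa^{1/2-\eps}.\qedhere$$
\end{proof}

We turn to Theorem \ref{t.model}. By cyclic symmetry we may assume that $y$ is plain and that the support $E$ of $H$ has $|E|\le m$. For each $x$ and each $n\in\Z$, let $e_x(n)$ be the measure of the set of those $z$ with integer component $n$ for which $(z,x)\in E$.

Let $\beta$ range over the powers of two in $[m/M,1]$. Define $Z_x^\beta=\{n:2\cM e_x(n)\le\beta\}$ for $\beta<1$, and $Z^1_x=\Z$. Let $F^\beta$ be the restriction of $F$ to the points $(x,y)$ for which $\beta$ is the least value with $-x-y\in Z_x^\beta$. The support of $F^\beta$ has measure $O(m/\beta)$. For the least $\beta$ this holds because $M\le2m/\beta$. For the other values it follows from the weak type inequality for $\cM$, since $y$ is plain.

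Exchanging $x$ and $z$, we obtain sets $\tilde Z_z^\alpha$ and a decomposition $G=\sum_\alpha G^\alpha$, where the support of $G^\alpha$ has measure $O(m/\alpha)$. There are $O(\log^2(2M/m))$ pairs $(\alpha,\beta)$, so it suffices to treat one of them. Put
$$\rho(z,x)=\max\{\dist(z,Z_x^\beta),\dist(x,\tilde Z_z^\alpha)\},\qquad H_k'=H_k1_{\rho\le2^k}.$$
An interval of length $2^k$ within distance $2^k$ of $Z_x^\beta$ lies in an interval of length $2^{k+1}$ that meets $Z_x^\beta$. So $H'$ has density $\beta$ in $z$, and likewise density $\alpha$ in $x$. Also $\var H'\le J_H$. Lemma \ref{l.sv} applies with $V_1\sim J_Fm/\beta$, $V_2\sim J_Gm/\alpha$ and $V_3=J_Hm$. Since $\alpha\beta\ge(m/M)^2$, it gives
$$\Lambda_L(F^\beta,G^\alpha,H')\lesssim(J_FJ_GJ_H)^{1/2}m(M/m)^{2\eps}.$$

On the cubes of side $2^k$ that occur in $\Lambda_L$ we have $|x+y+z|\le4L2^k$. So $F_k^\beta G_k^\alpha$ vanishes there unless $\rho\le4L2^k$. We may thus replace $H_k-H'_k$ by $H_k''=H_k1_{2^k<\rho\le4L2^k}$. Each point lies in the support of $H''_k$ for $O(\log2L)$ values of $k$. Taking absolute values inside the traces, we bound this last contribution by $3\sum_k\|H_k''\|_1\lesssim m\log(2L)$. \qed

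\section{The proof of Theorem \ref{t.Z}}\label{s.end}

Among any nonoverlapping increments, the $J$-th largest is at most $\cW_J/J$. Grouping the increments by rank gives
\begin{equation}\label{e.rank}
\cV^r\le\sum_{i\ge0}2^{i(1/r-1/2)}\,2^{-i/2}\cW_{2^i}.
\end{equation}

\subsection{The case $s>1$}
Order the points of $\Z^2$ by decreasing $|F|$, and group together the ranks in $[2^i,2^{i+1})$. This gives $F=\sum_i2^{-i/p}a_iF^i$, where $|F^i|\le1$, $F^i$ is supported on at most $2^i$ points, and $\|(a_i)\|_{\ell^p}\lesssim\|F\|_p$. Decompose $G$ and a nonnegative $H\in\ell^{s'}(\Z^2)$ in the same way, with coefficients $a'_j$ and $a''_l$. Let $c=\min(\frac1p,\frac1q,\frac1{s'})$ and $\eps=c/2$. Since $\frac1p+\frac1q+\frac1{s'}=1$, Theorem \ref{t.res} with plain variables yields
$$\langle\cW_J(\Pi_{K_N}(F,G)),H\rangle\lesssim J^{1/2}\sum_{i,j,l}a_ia'_ja''_l\,2^{-\frac c2(\max(i,j,l)-\min(i,j,l))}.$$
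Fix $j-i$ and $l-i$, and apply H\"older's inequality in $i$. The right side is then seen to be $O(J^{1/2}\|F\|_p\|G\|_q\|H\|_{s'})$. Duality and \eqref{e.rank} complete the proof.

\subsection{The case $s=1$}
We use a Calder\'on--Zygmund decomposition on each fiber. The bad part is treated as in the linear theory \cite{CJRW}. Let $M_0=\|F\|_p^p+\|G\|_q^q$ and
$$Y_x=\{y:\cM(|F(x,\cdot)|^p)(y)\le1\},\qquad \tilde Y_z=\{y:\cM(|G(\cdot,z)|^q)(y)\le1\}.$$
The exceptional set $\mathcal B=\{(z,x):-x-z\notin Y_x\cap\tilde Y_z\}$ has $|\mathcal B|\lesssim M_0$. We claim that for each finite set $E$ disjoint from $\mathcal B$
\begin{equation}\label{e.claim}
\sum_E\cW_J(\Pi_{K_N}(F,G))\lesssim J^{1/2}M,\qquad M=\max(M_0,|E|).
\end{equation}
Granting this, and using \eqref{e.rank}, we see that each of $J^{-1/2}\cW_J$ and $\cV^r$ exceeds a suitable constant on at most $M_0+|\mathcal B|$ points. Multiplying $F$ and $G$ by constants then gives the weak type bound at every level.

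For $k\ge1$ let $F_k=F1_{\dist(y,Y_x)\le2^{k+5}}$ and $G_k=G1_{\dist(y,\tilde Y_z)\le2^{k+5}}$. Define $b_N$ by
$$\Pi_{K_N}(F,G)=\sum_{k\ge1}\Pi_{K_N*c_k*\psi_k}(F_k,G_k)+b_N .$$

\emph{The good part.} The averages of $|F_k|^p$ and $|G_k|^q$ in $y$ over intervals of length $2^k$ are at most $33$. Let $F_k^i=2^{-i/p}F_k1_{2^{i-1}<|F|^p\le2^i}$, and define $G_k^i$ similarly with the exponent $q$. Fix $e\ge0$. Attach to $y$ the set $\Omega$ of the relevant indices $i$, where $i$ has mass $2^i/66$. Put
$$\mathbf F_k(x,(y,i))=F_k^{i+e}(x,y),\qquad\mathbf G_k((y,i),z)=G_k^i(y,z).$$
These are families with $\var\le1$. Their supports have measure at most $2^{-e}M$ and $M$, respectively. Since $\frac1p+\frac1q=1$, the pairs of levels $(i+e,i)$ contribute exactly $66\cdot2^{e/p}\,\Pi_{K_N}[\mathbf F,\mathbf G]$ to the good part. By Theorem \ref{t.res}, their contribution to \eqref{e.claim} is $O(J^{1/2}2^{e(1/p-1+\eps)}M)$. This is summable in $e$. The pairs of levels $(i,i+e)$ are treated symmetrically.

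\emph{The bad part.} Fix $(z,x)\notin\mathcal B$. For $y=t-x-z$ put
$$\phi(t)=F(x,y)G(y,z),\qquad\rho(t)=\max\{\dist(y,Y_x),\dist(y,\tilde Y_z)\}.$$
The function $\rho$ is $1$-Lipschitz and finitely supported, and $\rho(t)\le|t|$. Let $k(t)$ be the largest $k\ge1$ with $2^{k+5}<\rho(t)$, or $0$ if there is none. By Lemma \ref{l.rep},
$$b_N=\sum_{t:\,k(t)\ge1}\phi(t)\sum_{t'}\varphi_{k(t)}(t-t')\big(K_N(t)-K_N(t')\big),$$
and only terms with $|t-t'|\le\rho(t)/4$ occur. For both of our kernels, $N\mapsto K_N(t)-K_N(t')$ is a sum of two functions. One is supported between $|t|$ and $|t'|$ and has total variation $O(1/|t|)$. The other has total variation $O(\rho(t)/t^2)$.

Let $I$ run over the maximal dyadic intervals on which $\rho\ge4|I|$. They cover all relevant $t$. On $I$ we have $4|I|\le\rho\le10|I|$, and $|t|\sim t_I:=\min_I|t|$. The definition of $Y_x$ and $\tilde Y_z$ gives $\sum_I|\phi|\lesssim|I|$. Set
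$$\mathfrak m(z,x)=\sum_{t\ne0}\frac{\rho(t)}{t^2}\gtrsim\sum_I\frac{|I|^2}{t_I^2}.$$
The functions of the second kind contribute $O(\mathfrak m)$ to $\cV^2(b_N)$. Those of the first kind with $t\in I$ add up to a function of $N$ with total variation $O(|I|/t_I)$. If $N$ is in its support, then one of $\pm N$ is within $O(|I|)$ of $I$, and $\rho\sim|I|$ at that point. So these supports have bounded overlap, and each increment involves only $O(1)$ intervals $I$. Hence $\cV^2(b_N)\lesssim\mathfrak m+\mathfrak m^{1/2}\lesssim1+\mathfrak m$.

Finally,
$$\sum_x\sum_{y\notin Y_x}\sum_{y_0\in Y_x}\frac{\dist(y,Y_x)}{|y-y_0|^2}\lesssim\sum_x|\Z\setminus Y_x|\lesssim M_0,$$
and the same holds for the sets $\tilde Y_z$. Thus $\sum_E\mathfrak m\lesssim M_0$. Since $\cW_J\le J^{1/2}\cV^2$, the claim \eqref{e.claim} follows. \qed

\end{document}
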